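\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Gell-Mann--Oakes--Renner relation\\ for $O(N)$ spin systems in the ordered phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

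\begin{document}
\maketitle

\begin{abstract}
We determine the rate of exponential decay of transverse correlations in the Spin $O(N)$ model on $\Z^d$ in a small magnetic field $h$. For all $d\ge3$ and $N\ge2$, and at every temperature with positive spontaneous magnetisation, this rate $m_h$ is of order $\sqrt h$. More precisely, it obeys the Gell-Mann--Oakes--Renner relation $m_h^2\sim hM_h/\rho_h$, where $M_h$ is the magnetisation and $\rho_h$ is the spin stiffness. Earlier non-perturbative lower bounds were of order $h$ or $h^2$. We also show that the rescaled transverse spin converges to the massive Gaussian free field. The proof expresses the correlation through a Markov chain on the network formed by the open paths of the random path representation, and shows that this network is well connected in the whole ordered phase.
\end{abstract}

\section{Introduction}

The Spin $O(N)$ model attaches a unit vector of $\R^N$ to each site of a lattice and favours the alignment of neighbouring vectors. On $\Z^d$, $d\ge3$, its rotational symmetry is broken at low temperature \cite{FSS}. For $N\ge2$ the components orthogonal to the magnetisation, the Goldstone modes, then have slowly decaying correlations. A magnetic field $h>0$ makes these transverse correlations decay exponentially. This paper concerns the rate $m$ of that decay, called the \emph{mass}, when the field is small. Spin-wave theory predicts that $m^2\rho\approx hM$, where $M$ is the magnetisation and $\rho$ is the spin stiffness \cite{FBJ,HL}. In particle physics this is the relation of Gell-Mann, Oakes and Renner \cite{GOR} between the pion mass and the quark mass. Our main result establishes it at every temperature at which the symmetry is broken.

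For $N\le3$, positivity of the mass follows from the Lee--Yang theorem, by the method of Penrose and Lebowitz \cite{PL} as developed by Fr\"ohlich and Rodriguez \cite{FR1,FR2}. This gives $m\ge ch$. Lees and Taggi \cite{LT} treated all $N\ge2$ with a random path representation and obtained a rate of order $h^2$. At very low temperature, multi-scale expansions give detailed information on correlations \cite{BO}, but they do not reach the rest of the ordered phase.

To our knowledge, outside the perturbative regime even the bound $m\ge c\sqrt h$ is new for every $N$, including the XY and Heisenberg models. Our only assumption on the temperature is that the spontaneous magnetisation is positive.

\subsection{Model and main results}

Fix $d\ge3$, $N\ge2$ and $\beta>0$, and let $\T=(\Z/L\Z)^d$ with $L$ even. For a function $f$ of the spins $S_x=(S_x^1,\dots,S_x^N)\in\mathbb S^{N-1}$ set
\[
\langle f\rangle_{L,h}=\frac1{Z_{L,h}}\int f(S)\exp\Big(\beta\sum_{\{x,y\}}S_x\cdot S_y+h\sum_xS_x^N\Big)\prod_x dS_x,
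\]
where the first sum runs over the edges of $\T$ and $dS_x$ is the uniform probability measure. The pressure $\lim_LL^{-d}\log Z_{L,h}$ is convex in $h$. Its right derivative at $0$ is the \emph{spontaneous magnetisation} $M_*=M_*(\beta)$.

For each $h>0$ let $\langle\cdot\rangle_h$ be any weak limit point of $\langle\cdot\rangle_{L,h}$ as $L\to\infty$. Put $M_h=\langle S_0^N\rangle_h$ and $G_h(x)=\langle S_0^1S_x^1\rangle_h$. By convexity, $M_h\ge M_*$ and $M_h\to M_*$ as $h\downarrow0$. With $|x|$ the supremum norm, the \emph{mass} and the \emph{spin stiffness} are
\[
m_h=\liminf_{|x|\to\infty}\frac{-\log G_h(x)}{|x|},\qquad \rho_h=\frac{h^2}2\sum_{x\in\Z^d}x_1^2\,G_h(x).
\]
The name reflects the fact that turning the field by a slowly varying angle $\vartheta$ costs, to leading order, the free energy $\frac12\rho_h\|\nabla\vartheta\|_2^2$.

\begin{thm}\label{thm:main}
Let $d\ge3$, $N\ge2$, and suppose that $M_*(\beta)>0$. Then $0\le G_h(x)\le e^{-m_h|x|}$ for all $x$, and
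\begin{equation}\label{eq:gor}
\lim_{h\downarrow0}\frac{m_h^2\,\rho_h}{h\,M_h}=1.
\end{equation}
Moreover $\beta M_h^2-hM_h/4\le\rho_h\le\beta$, so that
\begin{equation}\label{eq:order}
\frac{M_*}\beta\le\liminf_{h\downarrow0}\frac{m_h^2}h\le\limsup_{h\downarrow0}\frac{m_h^2}h\le\frac1{\beta M_*}.
\end{equation}
\end{thm}

Since $M_*\to1$ as $\beta\to\infty$ \cite{FSS}, the two sides of \eqref{eq:order} agree asymptotically at low temperature. The proof also identifies the scaling limit.

\begin{thm}\label{thm:gff}
Under the same assumptions, let $f:\R^d\to\R$ be continuous with compact support. As $h\downarrow0$, the law under $\langle\cdot\rangle_h$ of
\[
\big(h\,m_h^d/M_h\big)^{1/2}\sum_xf(m_hx)\,S_x^1
\]
converges to the centred Gaussian law with variance $\int f\,(1-\Delta)^{-1}f$.
\end{thm}

\subsection{Proof method}

By the colour-switch lemma of \cite{LT}, $hG_h/M_h$ is the law of the displacement of a typical open path, or \emph{walk}, in a gas of interacting paths. A Mermin--Wagner argument shows that this displacement is typically at most of order $h^{-1/2}$. The difficulty is that the mass is a large deviation rate. A vanishing fraction of walks travelling much further would change it, so we need an estimate which holds for every starting point.

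We condition on the directed network formed by all the walks. The end-point of a walk then has the same law as that of a Markov chain on this network. This is a form of the BEST theorem \cite{BEST}. The idea of conditioning on the closed paths and computing expected minors appears in the proof of ordering for the quantum Heisenberg ferromagnet \cite{OAI}, which draws on \cite{DLM}. We analyse the chain with three ingredients.

\textbf{(i)} The network is locally connected. We prove a Gaussian domination bound for quadratic functions of the spin, which shows that the walks leave no large holes. A resampling argument, modelled on the sprinkling of Benjamini and Tassion \cite{BT}, then joins them together.

\textbf{(ii)} The drift of the chain averages out, by the complex rotation of McBryan and Spencer \cite{MS}. Together with (i) this gives heat kernel bounds, which are sharp only up to logarithms.

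\textbf{(iii)} The number of walks between two regions is concentrated, because the partition function has no zeros for nearby complex fields. This removes the logarithms. The maximum principle then forces the limit to be a killed Brownian motion, and a Peierls argument gives the exact exponential rate.

\paragraph{Organisation.} Section \ref{s:paths} introduces the paths and the Markov chain. Section \ref{s:conc} proves concentration. Sections \ref{s:holes} and \ref{s:conn} establish the density and the connectivity of the walks. Section \ref{s:chain} studies the chain, and Section \ref{s:proof} proves the theorems. The Appendix contains the zero-freeness statement used in Section \ref{s:conc}.

\subsubsection*{Notation}
\begin{center}
\begin{tabular}{ll}
$B_r(x)$ & the cube $\{y:|y-x|\le r\}$\\
$\xi$, $R$ & the scales $\lfloor h^{-1/2}\rfloor$ and $\lceil(\log\xi)^{16}\rceil$\\
$c$, $C$ & positive constants which do not depend on $h$ or $L$\\
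$\Theta$ & a factor of the form $C(\log\xi)^C$, changing from line to line\\
$Q_x$ & $(S_x^N)^2-(S_x^1)^2$\\
$\nabla_ef$ & the increment of $f$ along the edge $e$\\
$*$-connected & connected when points with $|x-y|=1$ count as adjacent
\end{tabular}
\end{center}
From Section \ref{s:holes} on, $M_*>0$ and $h$ is small. Statements on the torus are meant for all large $L$ in the sequence which defines $\langle\cdot\rangle_h$. How large may depend on $h$ and on the finitely many vertices involved.

\section{The random path representation}\label{s:paths}

\subsection{Random path model}

We use the representation of \cite{BU,LT}, with the colours summed out. Join a ghost vertex $g$ to every $x\in\T$. Let $J_e=\beta$ on the edges of $\T$ and $J_e=h$ on the ghost edges. A configuration consists of $n_e\ge0$ labelled \emph{links} on each edge $e$ and, at each $x\in\T$, a partition into pairs of the links touching $x$. Following the pairs, the links split into closed \emph{loops} and \emph{walks} from $g$ to $g$. If there are $\tau_x$ pairs at $x$, the weight of the configuration is
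\begin{equation}\label{eq:weight}
N^{\#\text{loops}}\prod_e\frac{J_e^{n_e}}{n_e!}\prod_{x\in\T}\mathcal U(\tau_x),\qquad\mathcal U(\tau)=\frac1{N(N+2)\cdots(N+2\tau-2)}.
\end{equation}
We sample a configuration with these weights, and orient each walk by an independent fair coin. The resulting law is $\P$. The first and last vertices in $\T$ of a walk $\gamma$ are its \emph{ends} $\gamma_+$ and $\gamma_-$. We write $n_x^\pm$ for the number of walks with $\gamma_\pm=x$.

The integral of $\prod_{i=1}^{2\tau}(\mathbf v_i\cdot S)$ over the sphere is $\mathcal U(\tau)$ times the sum over pairings of $\prod\mathbf v_i\cdot\mathbf v_j$. Expanding the exponential therefore gives, for complex vectors $\mathbf v_x$ and matrices $U_{xy}=U_{yx}^{T}$,
\begin{equation}\label{eq:expand}
\frac1{Z_{L,h}}\int e^{\beta\sum S_x\cdot U_{xy}S_y+h\sum\mathbf v_x\cdot S_x}\prod_xdS_x
=\E\Big[\prod_{\text{walks }\gamma}\mathbf v_{\gamma_+}\!\cdot U_\gamma\mathbf v_{\gamma_-}\prod_{\text{loops }\gamma}\frac{\operatorname{tr}U_\gamma}N\Big].
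\end{equation}
Here $U_\gamma$ is the ordered product along $\gamma$. From now on, sums and products over $\gamma$ run over walks.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(a)] $\E\,\#\{\gamma:\gamma_+=x,\gamma_-=y\}=\frac{h^2}2\langle S_x^1S_y^1\rangle_{L,h}$ and $\E\,n_x^\pm=\frac h2\langle S_0^N\rangle_{L,h}$.
\item[(b)] For $t\ge0$ and any set $F$ of edges, $\E\exp(t\sum_{e\in F}n_e)\le\exp\big((e^t-1)\sum_{e\in F}J_e\big)$.
\item[(c)] Let $a_{xy}=-a_{yx}$ be real numbers on the edges of $\T$, and let $a(\gamma)$ be their sum along $\gamma$. Then $\E\prod_\gamma\cosh a(\gamma)\le\exp\big(\beta\sum_e(\cosh a_e-1)\big)$.
\item[(d)] For $A,W\subset\T$ and a real function $f$ supported in $A$,
\[
\P(\text{every walk visiting $A$ has both ends in $W$})\le e^{h|W|}\big\langle e^{-\sum_xf_xQ_x}\big\rangle_{L,h}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
With $U=I$ and $\mathbf v_x=e_N+b(x)e_1$ or $\mathbf v_x=(1+b(x))e_N$, \eqref{eq:expand} reads
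\begin{equation}\label{eq:gen}
\big\langle e^{h\sum b(x)S_x^1}\big\rangle_{L,h}=\E\prod_\gamma\big(1+b(\gamma_+)b(\gamma_-)\big),\qquad
\big\langle e^{h\sum b(x)S_x^N}\big\rangle_{L,h}=\E\prod_x(1+b(x))^{n_{\{x,g\}}}.
\end{equation}
The terms of lowest order give (a). The left side of (b) is the ratio of partition functions obtained on multiplying the couplings in $F$ by $e^t$, and (b) follows since spins have length one.

For (c), let $\mathbf v_x=e_N$ and let $U_{xy}$ be the rotation of the $(1,N)$-plane by the angle $ia_{xy}$. A walk contributes $\cosh a(\gamma)$ to \eqref{eq:expand} and a loop contributes at least $1$. On the other side, $\Re S_x\cdot U_{xy}S_y\le S_x\cdot S_y+\cosh a_{xy}-1$.

For (d), expand $\langle\exp(h\sum_WS^1_x-\sum f_xQ_x)\rangle_{L,h}$ in spin components. This colours each loop with an element of $\{1,\dots,N\}$, each walk with both ends in $W$ with $1$ or $N$, and every other walk with $N$. If $\tau_x^i$ pairs at $x$ have colour $i$, the weight acquires the positive factor
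\[
\psi(f)=\prod_x\frac{\int e^{-f_xQ}\prod_i(S^i)^{2\tau_x^i}\,dS}{\int\prod_i(S^i)^{2\tau_x^i}\,dS}.
\]
Exchange the colours $1$ and $N$ on all loops and on all walks with both ends in $W$. On the event in (d) this turns $\psi(f)$ into $\psi(-f)$. By Cauchy--Schwarz $\psi(f)\psi(-f)\ge1$, so the average of $\psi(f)$ over colourings is at least $1$. There are at least $N^{\#\text{loops}}$ colourings. Hence the expectation which we expanded is at least the probability in (d).
\end{proof}

Part (a) contains the colour-switch lemma of \cite{LT}. It shows that
\[
\nu_{L,h}(x)=h\langle S_0^1S_x^1\rangle_{L,h}/\langle S_0^N\rangle_{L,h}
\]
is a probability measure on $\T$. We put $\nu_h=hG_h/M_h$.

\subsection{A Markov chain on the walks}

Let $\omega$ be the directed multigraph formed by the links of all walks. We also write $\omega$ for its set of vertices in $\T$. Each vertex has as many incoming as outgoing links. Let $\Fcal$ be the $\sigma$-algebra generated by the loops and by the labelled, oriented links of $\omega$. It does not record how the links of $\omega$ are paired.

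Let $(X_t)$, with law $P_x$, be the Markov chain on $\omega$ which crosses each outgoing link at rate one and is killed when it jumps to $g$. Denote by $X_\dagger$ its last vertex in $\T$. The generator is $-\Lcal$, where $\Lcal u(x)=\sum_{x\to y}(u(x)-u(y))$, the sum is over the links leaving $x$, and $u(g)=0$. Since in-degrees equal out-degrees,
\begin{equation}\label{eq:form}
\sum_xu(x)\Lcal u(x)=\tfrac12\Ecal(u),\qquad\Ecal(u):=\sum_{\text{links }x\to y\text{ of }\omega}(u(x)-u(y))^2,
\end{equation}
where ghost links are included. For the same reason $\Lcal^T$ corresponds to the chain with all links reversed. For functions $a,b$ on $\T$ set
\[
X(a,b)=\sum_\gamma a(\gamma_+)b(\gamma_-),\qquad\Kcal(a,b)=\E[X(a,b)\mid\Fcal].
\]

\begin{lem}\label{lem:best}
$\Kcal(a,b)=\sum_xa(x)\,n_x^+\,E_x[b(X_\dagger)]$.
\end{lem}

\begin{proof}
At every vertex choose independently a uniform bijection from incoming to outgoing links. The weight \eqref{eq:weight} and the number of walks are $\Fcal$-measurable. So, given $\Fcal$, the pairing of $\omega$ has the law of these bijections conditioned to form no cycle avoiding $g$. Let $\Pi$ be the $0$--$1$ matrix, indexed by links, which sends a link to its successor; links entering $g$ have none. Let $\bar\Pi$ be its unconditioned mean.

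Every minor of $\Pi$ has the corresponding minor of $\bar\Pi$ as its mean. Indeed, a minor which is not identically zero is, up to sign, a product of minors of the independent vertex blocks. A block minor of size at least two has mean zero, by exchanging two rows, and the corresponding minor of $\bar\Pi$ vanishes too. Hence $\det(I-\Pi)$ and $\operatorname{adj}(I-\Pi)$ have means $\det(I-\bar\Pi)$ and $\operatorname{adj}(I-\bar\Pi)$.

Let $l$ be a link leaving $g$. If $\Pi$ has no cycle, then $\det(I-\Pi)=1$ and $\operatorname{adj}(I-\Pi)_{ll'}$ is the indicator that the walk starting with $l$ contains $l'$. A cycle gives a singular diagonal block of $I-\Pi$ which does not contain $l$, and then both quantities vanish. The conditional probability that the walk from $l$ contains $l'$ is therefore $(I-\bar\Pi)^{-1}_{ll'}$. When $l'$ enters $g$, this is the probability that the chain is killed through $l'$.
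\end{proof}

\subsection{First bounds on the two-point function}

We use three standard consequences of reflection positivity \cite{FSS,FILS,GJ}.
\begin{itemize}
\item \emph{Infrared bound.} For $k\ne0$ in the dual torus, $\sum_x\langle S_0^1S_x^1\rangle_{L,h}e^{ik\cdot x}\le\big(2\beta\sum_i(1-\cos k_i)\big)^{-1}$. This holds for any single-site measure.
\item \emph{Chessboard estimate.} For functions $f_x\ge0$, $\langle\prod_xf_x(S_x)\rangle_{L,h}\le\prod_x\langle\prod_yf_x(S_y)\rangle_{L,h}^{1/|\T|}$.
\item \emph{Spectral representation.} $G_h(n,x')=\int\lambda^{|n|}e^{ip\cdot x'}\,\sigma(d\lambda,dp)$ for a finite positive measure $\sigma$ on $[0,1]\times[-\pi,\pi)^{d-1}$.
\end{itemize}
Testing the infrared bound against a Fej\'er kernel, and using that the zero mode is at most $1/h$, we get for $r\ge1$ and large $L$
\begin{equation}\label{eq:ir}
\sum_{|x|\le r}\langle S_0^1S_x^1\rangle_{L,h}\le Cr^2.
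\end{equation}

\begin{lem}\label{lem:first}
The measure $\nu_h$ is a probability measure, $0\le G_h(x)\le e^{-m_h|x|}$, and
\[
\beta M_h^2-hM_h/4\le\rho_h\le\beta,\qquad \rho_h\le hM_h/m_h^2.
\]
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:basic}(c) to $a=t\nabla f$, with $f=\cos kx_1$ and $f=\sin kx_1$, and let $t\to0$. By Lemma \ref{lem:basic}(a), for $k\in2\pi\Z/L$,
\[
h^2\sum_x\langle S_0^1S_x^1\rangle_{L,h}(1-\cos kx_1)\le2\beta(1-\cos k).
\]
The choice $k=2\pi/L$ bounds the second moment of $\nu_{L,h}$ uniformly in $L$, so $\nu_h$ has total mass one. Letting $L\to\infty$ and then $k\to0$ gives $\rho_h\le\beta$.

The measure $\sigma$ has mass at most $1$ and is supported in $\{\lambda\le e^{-m_h}\}$, which gives the pointwise bound. Summing over $x'$ with Fej\'er weights and passing to the limit shows that the first marginal of $\nu_h$ is a mixture of the laws $\frac{1-\lambda}{1+\lambda}\lambda^{|n|}$ with $\lambda\le e^{-m_h}$. Put $t=\lambda/(1-\lambda)^2\le m_h^{-2}$. Such a law has variance $2t$ and characteristic function $1/(1+2t(1-\cos k))$. Thus the mean of $t$ in the mixture is $\rho_h/(hM_h)$, which proves the last inequality. Finally, Jensen's inequality and the infrared bound at $k=\pi e_1$ give $(1+4\rho_h/(hM_h))^{-1}\le h/(4\beta M_h)$.
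\end{proof}

\section{Concentration of the number of walks}\label{s:conc}

Let $\Tcal=\{z\in\mathbb C^N:\Re z^N>\|\Im(z^1,\dots,z^{N-1})\|_2\}$.

\begin{prop}\label{prop:ly}
If $z_x\in\Tcal$ for all $x$, then $\int\exp(\beta\sum S_x\cdot S_y+\sum z_x\cdot S_x)\prod dS_x\ne0$.
\end{prop}

For $N\le3$, Lee--Yang theorems of this kind are classical \cite{Du,LS}; see \cite{Ko} for chains with even $N$. As we need the statement for every $N$, we prove it in the Appendix.

\begin{lem}\label{lem:conc}
Let $a,b:\T\to[-1,1]$. Suppose that one of them is supported in $A$, and that the other is supported in $A$ or identically $1$. Then, for $|\sigma|\le c$,
\[
\E\exp\big(\sigma[\Kcal(a,b)-\E\Kcal(a,b)]\big)\le\exp(C\sigma^2h|A|).
\]
\end{lem}

\begin{proof}
Let $f:\T\to[-1,1]$ be supported in $A$. By Proposition \ref{prop:ly}, the logarithms of the two functions in \eqref{eq:gen}, evaluated at $sf$, are holomorphic in $|s|<1$. They vanish at $0$ and have real part at most $h|A|$. By Carath\'eodory's inequality their Taylor coefficients are bounded by $2h|A|$. The first function is even, so with $\sigma=s^2\in[-\frac12,\frac12]$ we obtain
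\begin{equation}\label{eq:cum}
\Big|\log\E\prod_\gamma\big(1+\sigma f(\gamma_+)f(\gamma_-)\big)-\sigma\E X(f,f)\Big|\le4\sigma^2h|A|.
\end{equation}
Let $n_A$ be the number of ghost links at $A$. As $\log(1+t)\ge t-t^2$ for $|t|\le\frac12$,
\[
e^{\sigma X(f,f)}\le e^{2\sigma^2n_A}\prod_\gamma\big(1+2\sigma f(\gamma_+)f(\gamma_-)\big)^{1/2}\qquad(|\sigma|\le\tfrac14).
\]
Cauchy--Schwarz, \eqref{eq:cum} and Lemma \ref{lem:basic}(b) show that $X(f,f)$ satisfies the exponential bound of the lemma. The second function in \eqref{eq:gen} gives the same for $\sum_xf(x)n_{\{x,g\}}$.

The average of $X(a,b)$ over orientations is $X(\frac{a+b}2,\frac{a+b}2)-X(\frac{a-b}2,\frac{a-b}2)$. If, say, $b\equiv1$, it equals $\frac12\sum a(x)n_{\{x,g\}}$. In both cases it satisfies the bound. Given the unoriented configuration, $X(a,b)$ minus this average is a sum of at most $n_A$ independent symmetric variables bounded by $1$. Its conditional exponential moment is thus at most $e^{\sigma^2n_A/2}$, and Lemma \ref{lem:basic}(b) applies again. Cauchy--Schwarz gives the bound for $X(a,b)$, and Jensen's inequality gives it for $\Kcal(a,b)$.
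\end{proof}

\section{A bound on regions avoided by the walks}\label{s:holes}

We estimate the right side of Lemma \ref{lem:basic}(d). The first step is Gaussian domination for $Q$, with dilations in place of the usual translations.

\begin{lem}\label{lem:gd}
If $|a_e|\le\beta/4$ for all edges, then $\langle\exp\sum_ea_e\nabla_eQ\rangle_{L,h}\le\exp(C\sum_ea_e^2)$.
\end{lem}

\begin{proof}
For real $s,u$ let $\phi_{s,u}(t)=(2\beta e^{2u}/\pi)^{1/4}\exp(-\beta(e^ut-s)^2)$. Then
\[
k_u(s,s'):=\int_\R\phi_{s,u}\,\phi_{s',-u}=\frac1{\sqrt{\cosh2u}}\exp\Big(-\frac{\beta(e^{-u}s-e^us')^2}{2\cosh2u}\Big),\qquad\int_\R\phi_{s,u}\,\phi_{s',u}=k_0(s,s').
\]
Up to a constant, the Boltzmann weight of an edge is $\prod_ik_0(S_x^i,S_y^i)$. Given $u_{xy}=-u_{yx}$, let $Z(u)$ be the partition function in which the factors $i=N$ and $i=1$ are replaced by $k_{u_{xy}}$ and $k_{-u_{xy}}$.

Consider a reflection of $\T$ through edges, and write the kernels on the bisected edges as integrals over $t$. Cauchy--Schwarz and the second identity above give $Z(u)^2\le Z(u^+)Z(u^-)$. Here $u^\pm$ vanishes on the bisected edges, agrees with $u$ on one half of $\T$, and is extended by reflection. Since $Z(u)\to0$ at infinity, $Z$ has a maximiser; take one with as few non-zero entries as possible. If $u_e\ne0$, reflect through $e$. Both $u^\pm$ are then maximisers and one has fewer non-zero entries, a contradiction. Hence $Z(u)\le Z(0)$ for all $u$.

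Finally, let $a=\frac\beta2\tanh2u$ with $|a|\le\beta/4$. For $|s|,|s'|\le1$ we have $\log(k_u/k_0)(s,s')\ge a(s^2-s'^2)-Ca^2$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:Q}
There are $\eps,q>0$, independent of $h$, such that $\langle e^{-\sum f_xQ_x}\rangle_{L,h}\le e^{-q\sum f_x}$ whenever $0\le f_x\le\eps h$ for all $x$.
\end{lem}

\begin{proof}
In this proof $\langle\cdot\rangle$ is the measure $\langle\cdot\rangle_{L,h}$ tilted by $e^{-\lambda\sum_xQ_x}$, where $0\le\lambda\le\eps h$ and $\eps\le M_*/8$. By the chessboard estimate and integration in $\lambda$, it suffices to show that $\langle Q_0\rangle\ge q$. The tilt changes $L^{-d}\log Z$ by at most $\eps h$, at every value of the field. Convexity in the field then gives $\langle S_0^N\rangle\ge M_*/2$ for large $L$.

Given all the moduli $|S_x^i|$, the signs of the $N$ components are independent ferromagnetic Ising models with non-negative fields. So
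\[
Y:=h\sum_y\langle S_0^1S_y^1\mid\text{moduli}\rangle\ge0,\qquad\mu_z:=\langle S_z^N\mid\text{moduli}\rangle\ge0.
\]
Let $\Rcal_x=S_x^N\partial_{S_x^1}-S_x^1\partial_{S_x^N}$ and $\Rcal=\sum_x\Rcal_x$. Integration by parts gives $\langle\Rcal F\rangle=\sum_y\langle F\,S_y^1(h-4\lambda S_y^N)\rangle$. For a smooth function $\Psi$ of the $N$-th components it follows that
\begin{equation}\label{eq:ward}
\big|\langle\Rcal(S_0^1\Psi)\rangle-\langle Y\Psi\rangle\big|\le4\eps\langle Y|\Psi|\rangle.
\end{equation}
We use this three times. The choice $\Psi=1$ gives $\langle Y\rangle\le2$. The choice $\Psi=S_z^N$ gives
\[
|D_z-\langle Y\mu_z\rangle|\le8\eps,\qquad D_z:=\langle S_0^NS_z^N-S_0^1S_z^1\rangle.
\]
Thirdly, let $\Psi\ge0$ be a function of $S_u^N$. Only $\Rcal_0$ and $\Rcal_u$ act on $S_0^1\Psi$, and integrating each by parts gives $\langle Y\Psi\rangle\le C\langle\Psi\rangle$. As $S_u$ has a bounded density, $\langle Y\one\{|S_u^N|\le\delta\}\rangle\le C\delta$ for small $\delta>0$.

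Since $\langle Y\rangle\le2$, the bound \eqref{eq:ir} holds for the tilted measure. The average of $D_{z-z'}$ over $z,z'$ in a cube of side $r_0$ is therefore at least $M_*^2/4-Cr_0^{2-d}$. So for a suitable constant $r_0$ there is $z$ with $|z|\le r_0$ and $D_z\ge M_*^2/8$. Fix a path from $0$ to $z$ of length at most $dr_0$. If $|S_u^N|>\delta$ along it, Griffiths' inequalities give $\mu_0\ge c_\delta\mu_z$ with $c_\delta=\delta\tanh(\beta\delta^2)^{dr_0}$. Therefore
\[
\langle Q_0\rangle=D_0\ge c_\delta\big(M_*^2/8-8\eps-Cr_0\delta\big)-8\eps.
\]
Choose first $\delta$ and then $\eps$ small.
\end{proof}

For a finite non-empty set $A$ put $I(A)=\max_y\sum_{x\in A}(1+|x-y|)^{2-d}$.

\begin{prop}\label{prop:holes}
Let $A_i,W_i\subset B_\xi(x_i)$, $i=1,\dots,k$, where the cubes $B_\xi(x_i)$ are disjoint. Then
\[
\P\big(\text{for all $i$, every walk visiting $A_i$ has both ends in $W_i$}\big)\le\prod_{i=1}^k\exp\Big(h|W_i|-c\,\frac{|A_i|}{I(A_i)}\Big).
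\]
\end{prop}

\begin{proof}
For $x,y\in B_\xi(x_i)$ take a lattice path in this cube which stays within bounded distance of the segment $[x,y]$. Averaging the corresponding unit flows over $y$ gives a flow $\theta^x$ from $x$ to the uniform measure on the cube, with $|\theta_e^x|\le C(1+\operatorname{dist}(x,e))^{1-d}$. In particular $\sum_e|\theta_e^x\theta_e^{x'}|\le C(1+|x-x'|)^{2-d}$.

Let $f=\sum_it_i\one_{A_i}$ with $t_i=c_1/I(A_i)$, and let $\bar f$ be obtained by averaging $f$ over each cube. Then $\sum(f_x-\bar f_x)Q_x=\sum a_e\nabla_eQ$, where $a$ is, up to sign, $\sum_xf_x\theta^x$. We have
\[
\|a\|_\infty\le Cc_1,\qquad\|a\|_2^2\le Cc_1\sum_xf_x,\qquad\bar f\le Cc_1h,
\]
the last because $I(A_i)\ge c|A_i|\xi^{2-d}$. For small $c_1$, Cauchy--Schwarz and Lemmas \ref{lem:gd} and \ref{lem:Q} give $\langle e^{-\sum f_xQ_x}\rangle_{L,h}\le e^{-\frac q2\sum f_x}$. Now apply Lemma \ref{lem:basic}(d).
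\end{proof}

\section{Resampling and connectivity of the walks}\label{s:conn}

\begin{defn}
A family of events $(E_x)_{x\in\Z^d}$ is \emph{rare} if there are $c,C$ such that, for all small $h$, all $k$, and all $x_1,\dots,x_k$ at mutual distance at least $C\xi$,
\[
\P(E_{x_1}\cap\dots\cap E_{x_k})\le\exp(-ck\log^2\xi).
\]
\end{defn}

A union of a bounded number of rare families is rare, since one of them accounts for a fixed fraction of the points. When proving that a family is rare we can afford a union bound over $\xi^C$ choices at each $x_i$.

A walk is \emph{long} if its diameter exceeds $2R$, and \emph{short} otherwise. A vertex $x$ is \emph{regular} if
\begin{enumerate}
\item[(R1)] some long walk visits $B_{R/4}(x)$, and
\item[(R2)] any two vertices of $B_{R/2}(x)$ visited by long walks are joined within $B_R(x)$ by links of $\omega$, regardless of orientation.
\end{enumerate}

\begin{prop}\label{prop:reg}
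The events $\{x\text{ is not regular}\}$ form a rare family.
\end{prop}

\begin{proof}
Failure of (R1) is rare by Proposition \ref{prop:holes} with $A_i=B_{R/4}(x_i)$ and $W_i=B_{3R}(x_i)$.

For (R2), write $B=B_R(x)$ and $B^j=B_{R-j\lfloor R/4d\rfloor}(x)$, $0\le j\le2d$. A \emph{segment} is a maximal stretch inside $B$ of a walk which is not contained in $B$. There are no more segments than links on the edges leaving $B$. By Lemma \ref{lem:basic}(b), it is rare that there are more than $R^d$ of them.

A \emph{$j$-class} is a class of the equivalence relation on segments generated by sharing a vertex of $B\setminus B^j$. Let $V_j$ be the number of $j$-classes which visit $B^j$. It is non-increasing in $j$, and (R2) holds if $V_{2d}\le1$.

Let $\ell$ and $K_0$ be large constants. A \emph{block} is a cube $\ell z+\{0,\dots,\ell-1\}^d$, and its \emph{cell} is its $(d+1)\ell$-neighbourhood. We only consider blocks whose cell lies in $B$. A block is \emph{empty} if no segment visits it, \emph{heavy} if more than $K_0$ links touch its cell, and \emph{defective} if it is empty or heavy. A \emph{$j$-contact} is a non-defective block whose cell lies in $B^j\setminus B^{j+1}$ and is visited by two different $(j+1)$-classes.

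\medskip\noindent\textbf{Step 1: it is rare that a $*$-connected union of defective blocks has diameter at least $R^{1/4}$.}
We use a binary tree embedding, as in \cite{Ra}. Index blocks by $\Z^d$ and let $\mathcal A_0(z)=\{\{z\}\}$. Let $\mathcal A_{n+1}(z)$ consist of the unions of a set in $\mathcal A_n(z)$ and a set in $\mathcal A_n(z')$, where $|z'-z|=3\cdot4^n$. By induction, sets in $\mathcal A_n(z)$ lie within distance $4^n-1$ of $z$. The two parts of such a union are thus more than $4^n$ apart. Hence a set in $\mathcal A_n(z)$ has $2^n$ points, and for each of its points $y$ the sum of $(1+|y-y'|)^{2-d}$ over its points $y'$ is at most $3$. From $|\mathcal A_{n+1}|\le(7\cdot4^n)^d|\mathcal A_n|^2$ we get $|\mathcal A_n|\le C^{2^n}$. Again by induction, a $*$-connected set of diameter at least $2\cdot4^n$ contains a member of $\mathcal A_n(z)$ for each of its points $z$.

Take the largest $n$ with $4^{n+1}\ell\le R^{1/4}$. On the event in question, some member of some $\mathcal A_n(z)$ contains $2^{n-1}$ empty blocks or $2^{n-1}$ heavy blocks. There are at most $CR^dC^{2^n}$ choices of these blocks. In this step constants do not depend on $\ell$ or $K_0$.

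If the blocks are empty, their union $A$ has $I(A)\le C\ell^2$. Proposition \ref{prop:holes} with $W=B$ then gives a factor $C\exp(-c\ell^{d-2}2^n)$. If they are heavy, we use that cells overlap with bounded multiplicity, and Lemma \ref{lem:basic}(b) gives a factor $\exp((C\ell^d-cK_0)2^n)$. In both cases the factors multiply over distant points $x_i$. We fix first $\ell$ and then $K_0$ large. Since $2^n$ is of order $R^{1/8}\ge\log^2\xi$, the claim follows.

\medskip\noindent\textbf{Step 2: it is rare that there are more than $C(V_j+\sqrt R)$ $j$-contacts.}
The cells in $B^j\setminus B^{j+1}$ split into $(2d+3)^d$ families of disjoint cells, and we may treat one family. Call a link \emph{inner} if both its end-points lie in the same cell of the family. Condition on the other links, on the pairings outside the cells, and, for each cell, on how the paths through it match up the non-inner links touching it. These data determine the segments (apart from their course inside the cells), the cells each segment visits, the $j$-classes and $V_j$.

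By the product form of \eqref{eq:weight}, the configurations inside different cells are now independent. The law of each depends only on the positions of the incident links and their matching. A cell is \emph{full} if one segment visits all its vertices. Suppose that a cell is visited by a segment and touched by at most $K_0$ non-inner links. There are only finitely many such boundary data, and each admits a full configuration. So the cell is full with conditional probability at least some constant $p>0$.

We now argue as in the sampling lemma of \cite{KKT}. Start with the $V_j$ classes as separate groups and reveal the cells one by one. A cell is \emph{active} if at most $K_0$ non-inner links touch it and two different current groups visit it. If an active cell is full, merge all groups visiting it. Every group stays within one $(j+1)$-class, so the cell of every $j$-contact in the family is active. There are at most $V_j$ mergers. With $t=\lceil2(V_j+\sqrt R)/p\rceil$, the conditional probability of at least $t$ active cells is at most
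\[
\P\big(\mathrm{Bin}(t,p)\le V_j\big)\le e^{-\sqrt R/4}.
\]
For several distant $x_i$ we condition simultaneously, and these bounds multiply.

\medskip\noindent\textbf{Step 3: outside the event of Step 1, if $V_{j+1}\ge2$ then there are at least $cR^{3/4}V_{j+1}$ $j$-contacts.}
Let $\mathcal C$ be a $(j+1)$-class visiting $B^{j+1}$. Let $O$ be the set of vertices of $B\setminus B^{j+1}$ visited by other $(j+1)$-classes; $\mathcal C$ does not visit $O$. Let $H$ be the set of vertices which can be reached from $\mathcal C$ in at most $d\ell$ steps within $B\setminus O$. This set is connected. Since $V_{j+1}\ge2$, the set $O$ contains a path crossing $B\setminus B^{j+1}$. Let $H'$ be the component of $B\setminus H$ containing this path.

The set $\Sigma$ of vertices of $H'$ with a neighbour in $H$ is $*$-connected. This holds for any connected subset $H$ of a box and any component $H'$ of its complement \cite{DP,Ti}. Each sphere $\{|y-x|=t\}$ in $B\setminus B^{j+1}$ is connected and meets both $H$ and $H'$, so it meets $\Sigma$. Thus $\Sigma$ crosses $cR^{3/4}$ well separated layers of width $2R^{1/4}$ in the interior of $B^j\setminus B^{j+1}$. In each layer it contains a vertex $y$ of a non-defective block.

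This block meets $O$. Otherwise, being non-empty, it would be visited by $\mathcal C$, and then $y$ would belong to $H$. Its cell is visited by $\mathcal C$, because $y$ has a neighbour in $H$. So the block is a $j$-contact. The cell of a contact is visited by at most $K_0$ classes, and the claim follows by summing over $\mathcal C$.

\medskip
Outside the rare events above, $V_0\le R^d$, and $V_{j+1}\le CR^{-3/4}(V_j+\sqrt R)$ whenever $V_{j+1}\ge2$. If $V_{2d}\ge2$, iteration gives $V_{2d}\le CR^{-1/4}$, which is absurd for small $h$.
\end{proof}

\section{The Markov chain in a good environment}\label{s:chain}

Fix an integer $K\ge2$, on which constants may now depend. Given a centre $o\in\Z^d$, put $\Lambda_j=B_{jK\xi}(o)$. Partition $\Z^d$ into cubes of side $s=\lceil\xi^{1-1/(12d)}\rceil$, called \emph{tiles}. Let $j_i(x)$ be the number of steps from $x$ to $x+e_i$ made by long walks, minus the number in the opposite direction. Let $g_x$ be the Green function of $-\Delta$ on $\Z^d$ with pole $x$.

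\begin{defn}
The centre $o$ is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] Every vertex of $\Lambda_5$ is regular and is touched by at most $R$ links.
\item[(G2)] $|\sum_{x\in\Lambda_5}j_i(x)\nabla_eg_x|\le R$ for all $i$ and all edges $e$ in $\Lambda_5$.
\item[(G3)] For all tiles $T,T'\subset\Lambda_5$, the variables $\Kcal(\one_T,\one_{T'})$ and $n^\pm(T)=\sum_{x\in T}n_x^\pm$ are within $\xi^{d-9/4}$ of their means.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:good}
The events $\{o\text{ is not good}\}$ form a rare family.
\end{lem}

\begin{proof}
For (G1) use Proposition \ref{prop:reg} and Lemma \ref{lem:basic}(b).

For (G2), note that $\sum_x(\nabla_eg_x)^2\le C$. Add up, with signs, one sum from (G2) at each of $k$ distant centres. The result has the form $\sum_{\gamma\text{ long}}a(\gamma)$ with $\|a\|_\infty\le C$ and $\|a\|_2^2\le Ck$. Averaging over orientations and using Lemma \ref{lem:basic}(c), its exponential has mean at most $e^{Ck}$. So it exceeds $kR$ with probability at most $e^{(C-R)k}$.

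For (G3), suppose that $\sigma_i[\Kcal(\one_{T_i},\one_{T_i'})-\E\Kcal(\one_{T_i},\one_{T_i'})]>\xi^{d-9/4}$ at $k$ distant centres, with $\sigma_i=\pm1$. For signs $\eta_i$ let $a=\sum\sigma_i\eta_i\one_{T_i}$ and $b=\sum\eta_i\one_{T_i'}$. Averaging over $\eta$ removes the cross terms, so $\Kcal(a,b)-\E\Kcal(a,b)>k\xi^{d-9/4}$ for some $\eta$. By Lemma \ref{lem:conc} with $\sigma=c\xi^{-1/4}$, this has probability at most $2^k\exp(-ck\xi^{d-5/2})$. The same lemma applies to $n^+(T)=\Kcal(\one_T,1)$ and $n^-(T)=\Kcal(1,\one_T)$.
\end{proof}

In the rest of this section $o$ is good and the arguments are deterministic. For $x\in\Lambda_5$ choose $x^*\in B_{R/4}(x)$ on a long walk, with $x^*=x$ when possible. For a function $u$ on $\omega$ set $u^*(x)=u(x^*)$. If $x,y$ are neighbours, then $x^*$ and $y^*$ are joined by links of $\omega$ within $B_R(x)$. A vertex $x$ of a short walk is joined to $g$ within $B_{2R}(x)$. Cauchy--Schwarz along these paths gives
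\begin{equation}\label{eq:ext}
\sum_{e\subset\Lambda_5}(\nabla_eu^*)^2+\sum_{x\in\Lambda_5\text{ on a short walk}}u(x)^2\le\Theta\,\Ecal(u).
\end{equation}
The next lemma adapts the methods of Nash and Davies; compare \cite{CKS,Os}.

\begin{lem}\label{lem:heat}
For each integer $r\in[\sqrt\xi,\xi]$ there is a time $t$ with the following property. If $x\in\omega$ and $B_r(x)\subset\Lambda_4$, then
\begin{gather*}
P_x\big(X\text{ visits }\T\setminus B_r(x)\text{ by time }t\big)\le1/\xi,\\
P_x\big(X\text{ stays in }B_r(x)\text{ up to time }t,\ X_t=y\big)\le\Theta r^{-d}\quad\text{for all }y.
\end{gather*}
\end{lem}

\begin{proof}
Let $p_t$ be the transition kernel of the chain killed on leaving $\Lambda_4$, and let $u$ be supported in $\omega\cap\Lambda_4$. By \eqref{eq:ext} and the Sobolev inequality on $\Z^d$ applied to $u^*$, we have $\|u\|_{2d/(d-2)}^2\le\Theta\Ecal(u)$. H\"older's inequality gives $\|u\|_2^{2+4/d}\le\Theta\Ecal(u)\|u\|_1^{4/d}$. Both $p_t$ and its transpose contract $\ell^1$, and by \eqref{eq:form} both satisfy $\frac d{dt}\|u_t\|_2^2=-\Ecal(u_t)$. So both map $\ell^1$ to $\ell^2$ with norm at most $\Theta t^{-d/4}$, and
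\begin{equation}\label{eq:nash}
p_t(x,y)\le\Theta t^{-d/2}.
\end{equation}

We next bound the drift. A finitely supported function $V$ on $\Z^d$ satisfies $V(x)=\sum_e\nabla_eg_x\nabla_eV$. Take $V(x)=u^*(x)u^*(x+e_i)$. By (G2), \eqref{eq:ext} and $\|u^*\|_2\le\Theta\|u\|_2$,
\[
\Big|\sum_xj_i(x)u(x)u(x+e_i)\Big|\le R\sum_e|\nabla_eV|\le\Theta\|u\|_2\Ecal(u)^{1/2}.
\]
The analogous sum for the short walks is at most $\Theta\min\{\|u\|_2^2,\Ecal(u)\}$, by (G1) and \eqref{eq:ext}. Hence, for $\varphi(x)=\alpha x_i$ with $|\alpha|\le1$,
\begin{align*}
\sum_xu\,e^\varphi\Lcal(e^{-\varphi}u)&=\tfrac12\Ecal(u)-\sum_{x\to y}\big(e^{\varphi(x)-\varphi(y)}-1\big)u(x)u(y)\\
&\ge\tfrac12\Ecal(u)-\Theta|\alpha|\,\|u\|_2\Ecal(u)^{1/2}-\Theta\alpha^2\|u\|_2^2\ \ge\ -\Theta_0\alpha^2\|u\|_2^2,
\end{align*}
for a fixed $\Theta_0=C(\log\xi)^C$. It follows that $p_t(x,y)\le\exp(\Theta_0\alpha^2t-\alpha|x-y|)$ for $0\le\alpha\le1$.

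Choose $\alpha=\log^2\xi/r$ and $t=1/(\Theta_0\alpha^2)$. The expected number of jumps which the killed chain makes by time $t$ from vertices at distance $r$ from $x$ is at most $CRr^{d-1}t\,e^{1-\log^2\xi}\le1/\xi$. This is the first claim. The second is \eqref{eq:nash}.
\end{proof}

The next proposition compares the chain with its average, uniformly in the starting point. The comparison has to involve $b(x)$, since a chain which starts next to a ghost link may be killed at once.

\begin{prop}\label{prop:key}
Let $b:\T\to[-1,1]$ be supported in $\Lambda_2$ and satisfy $|b(x)-b(y)|\le|x-y|/\xi$. Put $u(x)=E_x[b(X_\dagger)]$ and $\bar u=\nu_{L,h}*b$. Then
\begin{equation}\label{eq:avg}
\frac1{n^+(T)}\sum_{x\in T}n_x^+u(x)=\bar u(y)+O(s/\xi)
\end{equation}
for every tile $T\subset\Lambda_5$ and $y\in T$. Moreover, for every $x\in\omega\cap\Lambda_2$,
\begin{equation}\label{eq:key}
\min\{b(x),\bar u(x)\}-\xi^{-c}\le u(x)\le\max\{b(x),\bar u(x)\}+\xi^{-c}.
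\end{equation}
\end{prop}

\begin{proof}
The function $\bar u$ has the same Lipschitz bound as $b$. By Lemma \ref{lem:best} the sum in \eqref{eq:avg} is $\Kcal(\one_T,b)$. By Lemma \ref{lem:basic}(a) its mean is $\E n^+(T)$ times the average of $\bar u$ over $T$, and $\E n^+(T)$ is of order $hs^d$. Approximate $b$ within $s/\xi$ by a function constant on tiles, and apply (G3) to each of the $O((\xi/s)^d)$ tiles. Since $(\xi/s)^d\xi^{d-9/4}\le Chs^d\cdot s/\xi$, this proves \eqref{eq:avg}.

By (G3) there are at most $C\xi^{d-2}$ ghost links within distance $2R$ of $\Lambda_4$. So short walks visit at most $\Theta\xi^{d-2}$ vertices of $\Lambda_4$. Also $\Lcal u=n^-b$, so $\Ecal(u)=2\sum n_x^-b(x)u(x)\le C\xi^{d-2}$. For a tile $T$ meeting $\Lambda_3$, let $T^+$ be its $s$-neighbourhood and $v_T$ the average of $u^*$ over $T^+$. Set $\delta_T=\sum_{y\in\omega\cap T^+}|u(y)-v_T|$. The $\ell^1$ Poincar\'e inequality in cubes, Cauchy--Schwarz and \eqref{eq:ext} give
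\[
\sum_T\delta_T\le Cs\sum_{e\subset\Lambda_4}|\nabla_eu^*|+\Theta\xi^{d-2}\le\Theta s\xi^{d-1}.
\]
For every $t$ the Markov property reads
\begin{equation}\label{eq:markov}
u(x)=E_x[u(X_t);\text{ alive at }t]+E_x[b(X_\dagger);\text{ killed by }t].
\end{equation}
With Lemma \ref{lem:heat} for $r=s$ this yields, for $x\in\omega\cap T$,
\[
|u(x)-v_T|\le2P_x(X_\dagger\in T^+)+2/\xi+\Theta s^{-d}\delta_T.
\]
Average this with the weights $n_x^+/n^+(T)$. The first term becomes $2\Kcal(\one_T,\one_{T^+})/n^+(T)$, which is $O(s/\xi)$ by (G3) and \eqref{eq:ir}. By \eqref{eq:avg}, we get $|\bar u(y)-v_T|\le Cs/\xi+\Theta s^{-d}\delta_T$ for $y\in T$. Summing over $y$ and $T$,
\[
\sum_{y\in\omega\cap\Lambda_3}|u(y)-\bar u(y)|\le\Theta s\xi^{d-1}.
\]
Finally, use \eqref{eq:markov} and Lemma \ref{lem:heat} with $r=\lceil\xi^{1-1/(24d^2)}\rceil$. For $x\in\omega\cap\Lambda_2$, the value $u(x)$ differs from a convex combination of $b(x)$ and $\bar u(x)$ by at most $Cr/\xi+\Theta r^{-d}s\xi^{d-1}\le\xi^{-c}$.
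\end{proof}

\section{Proof of the main theorems and remarks}\label{s:proof}

Let $\tilde\nu_h$ be the image of $\nu_h$ under $x\mapsto x/\xi$. By Lemma \ref{lem:first} its second moment is bounded. Every sequence $h\downarrow0$ thus has a subsequence along which $\tilde\nu_h$ converges weakly to a probability measure $\nu$. It suffices to argue along such a subsequence. By lattice symmetry and Fatou's lemma, $\nu$ is symmetric and
\begin{equation}\label{eq:D}
\int x_ix_j\,d\nu=2D\delta_{ij},\qquad D\le\liminf\rho_h/M_h.
\end{equation}

\subsection{Identification of the limit}

\begin{lem}\label{lem:id}
We have $D>0$, and the characteristic function of $\nu$ is $\hat\nu(k)=1/(1+D\|k\|_2^2)$.
\end{lem}

\begin{proof}
Let $f:\R^d\to\R$ be Lipschitz with compact support, let $U=\nu*f$, and let $B$ be a closed cube centred at $0$. We claim that
\begin{equation}\label{eq:mp}
U(0)\le\max\Big\{\max_{\partial B}U,\ \max_Bf\Big\}.
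\end{equation}
After multiplying $f$ by a small constant, $b=f(\cdot/\xi)$ satisfies the assumptions of Proposition \ref{prop:key} with $o=0$ and $K$ large. By Lemma \ref{lem:good} there is a configuration in which $0$ is good, and we fix one. A chain started in $\xi B$ is either killed from $\xi B$ or first reaches its boundary. Applying \eqref{eq:key} on the boundary, we see that on $\omega\cap\xi B$ the function $u$ is at most the right side of \eqref{eq:mp} plus $o(1)$. By \eqref{eq:avg}, a weighted average of $u$ over the tile containing $0$ is $U(0)+o(1)$. This proves \eqref{eq:mp}.

Since $\nu$ has a finite second moment, \eqref{eq:mp} extends by truncation to smooth $f$ of quadratic growth. If $U$ has a strict local maximum at $0$, shrinking $B$ gives $U(0)\le f(0)$. For $\eps>0$ and either sign take
\begin{align*}
f(x)&=\pm\big[\cos(k\cdot x)+\tfrac12\hat\nu(k)(k\cdot x)^2\big]-\eps\|x\|_2^2,\quad\text{so that}\\
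U(x)&=\pm\hat\nu(k)\big[\cos(k\cdot x)+\tfrac12(k\cdot x)^2+D\|k\|_2^2\big]-\eps\big(\|x\|_2^2+2dD\big).
\end{align*}
This $U$ has a strict local maximum at $0$. Hence $\pm[\hat\nu(k)(1+D\|k\|_2^2)-1]\le2dD\eps$, and we let $\eps\to0$. The infrared bound gives $\hat\nu(k)\le1/(\beta M_*\|k\|_2^2)$, so $D>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lem:id}, each marginal of $\nu$ is two-sided exponential with rate $D^{-1/2}$. Fix $\eps\in(0,1)$, and take $K$ so large that
\[
\theta:=3d\,e^{-(K-1)/\sqrt D}<1.
\]
We first show that, for small $h$, if $o$ is good and $x\in\omega\cap\Lambda_1$, then
\begin{equation}\label{eq:exit}
P_x(X\text{ reaches distance }K\xi\text{ from }x)\le\theta.
\end{equation}
Apply \eqref{eq:key} with $b(y)=\min\{1,(K-|y-x|/\xi)_+\}$. At $x$ it gives $u(x)\ge1-\theta/3-o(1)$. If $|y-x|=K\xi$, then $b(y)=0$, and $\bar u(y)\le\frac12$ by reflection symmetry, so $u(y)\le\frac12+o(1)$. Call $\pi$ the probability in \eqref{eq:exit}. The strong Markov property gives $u(x)\le1-\pi(\frac12-o(1))$, and \eqref{eq:exit} follows.

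Call $z\in\Z^d$ good if the centre $K\xi z$ is good. Let $\Omega_k$ be the event that every self-avoiding $*$-path of $k$ sites starting at $0$ has at least $(1-\eps)k$ good sites. Among any $\eps k$ sites there are $c\eps k$ whose centres are at mutual distance at least $C\xi$. By Lemma \ref{lem:good}, for small $h$ and all $k$,
\[
\P(\Omega_k^c)\le(2\cdot3^d)^k\,e^{-c\eps k\log^2\xi}\le\theta^{2k}.
\]
Start the chain at $Y_0=0$, and let $Y_{i+1}$ be the first vertex at distance $K\xi$ from $Y_i$ which it visits after $Y_i$. The sites $\lfloor Y_i/K\xi\rfloor$ form a $*$-path. If $|X_\dagger|\ge(k+1)K\xi$, this path reaches distance $k$. On $\Omega_k$ the chain has then completed at least $(1-\eps)k$ steps $Y_i\to Y_{i+1}$ from good sites. By \eqref{eq:exit}, each such step is completed with conditional probability at most $\theta$. Lemmas \ref{lem:basic} and \ref{lem:best} now give, for $|y|\ge(k+1)K\xi$,
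\[
\frac{h^2}2\langle S_0^1S_y^1\rangle_{L,h}=\E\big[n_0^+P_0(X_\dagger=y)\big]\le\theta^{(1-\eps)k}\,\E n_0^++\E\big[n_0^+\one_{\Omega_k^c}\big]\le C\theta^{(1-\eps)k}.
\]
Let $L\to\infty$ and then $|y|\to\infty$. We find that $m_h\xi\ge(1-\eps)K^{-1}\log(1/\theta)$ for all small $h$ in our subsequence. Letting $K\to\infty$ and $\eps\to0$,
\[
\liminf m_h^2/h\ge1/D.
\]
On the other hand, $m_h^2/h\le M_h/\rho_h$ by Lemma \ref{lem:first}, and $\limsup M_h/\rho_h\le1/D$ by \eqref{eq:D}. Therefore
\begin{equation}\label{eq:both}
m_h^2/h\to1/D\qquad\text{and}\qquad M_h/\rho_h\to1/D.
\end{equation}
This proves \eqref{eq:gor}. The remaining claims follow from Lemma \ref{lem:first}.\qed

\subsection{Proof of Theorem \ref{thm:gff}}

Denote the variable in the theorem by $\Phi_h$. By Lemma \ref{lem:id} and \eqref{eq:both}, the image of $\nu_h$ under $x\mapsto m_hx$ converges to the law with characteristic function $1/(1+\|k\|_2^2)$. Hence
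\[
\langle\Phi_h^2\rangle_h=m_h^d\sum_{x,y}f(m_hx)f(m_hy)\nu_h(y-x)\longrightarrow\int f\,(1-\Delta)^{-1}f.
\]
We may assume $|f|\le1$. For real $t$ apply \eqref{eq:gen} and \eqref{eq:cum} with $\sigma=t^2m_h^d/(hM_h)$, which tends to zero, and $|A|\le Cm_h^{-d}$. This gives
\[
\big|\log\langle e^{t\Phi_h}\rangle_h-\tfrac12t^2\langle\Phi_h^2\rangle_h\big|\le Ct^4m_h^d/h\longrightarrow0,
\]
because $m_h^2\le Ch$ and $d\ge3$.\qed

\subsection{Remarks}

The stiffness in \eqref{eq:gor} is evaluated at the same field as the mass. We have shown that its limit points lie in $[\beta M_*^2,\beta]$, but not that it converges as $h\downarrow0$. By Theorem \ref{thm:main}, it converges if and only if $m_h/\sqrt h$ does.

Lemmas \ref{lem:basic}, \ref{lem:best} and \ref{lem:conc} do not use reflection positivity. We need it in Section \ref{s:holes}, and for the infrared bound and the spectral representation. The argument says nothing about temperatures with $M_*=0$, where the critical behaviour of the mass remains open.

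\section*{Appendix}

\textbf{\textit{Proof of Proposition \ref{prop:ly}.}}
Write $z=(i\zeta_1,\dots,i\zeta_{N-1},\zeta_0)$ and $\mathsf q(\zeta)=\zeta_0^2-\sum_{j\ge1}\zeta_j^2$. Then $z\cdot z=\mathsf q(\zeta)$, and the Laplacian in $z$ becomes $\Box=\partial_0^2-\sum_{j\ge1}\partial_j^2$. The set $\Tcal$ becomes $V+i\R^N$, where $V=\{v\in\R^N:v_0>0,\ \mathsf q(v)>0\}$. Let $e=(1,0,\dots,0)$. Fix $n$, and let $\mathcal P$ be the set of polynomials of degree at most $n$ without zeros in $\Tcal$. It is invariant under dilations and under translations by $\overline\Tcal$. By Hurwitz's theorem, $\mathcal P\cup\{0\}$ is closed.

\emph{Step 1. Let $P\in\mathcal P$ and $\zeta\in\Tcal$. If $y\mapsto|P(\zeta+iy)|$, $y\in\R^N$, is minimal at $0$, then $\Re(\Box P/P)(\zeta)\ge0$.}

At $\zeta$ the vector $l=\nabla\log P$ is real, and $A=-\Re\nabla^2\log P$ is positive semi-definite. For $v\in V$ write $P(\zeta+tv)/P(\zeta)=\prod_j(1+tc_j)$. There are no zeros with $\Re t\ge0$, so $\Re c_j\ge0$. Thus $l\cdot v=\sum\Re c_j\ge0$ and $A(v,v)=\sum\Re(c_j^2)\le(l\cdot v)^2$. In particular $l\in\overline V$.

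The trace $\tau=A_{00}-\sum_{j\ge1}A_{jj}$ is Lorentz invariant. Computing it in a frame with time axis $v$ gives $\tau\le A(v,v)/\mathsf q(v)\le(l\cdot v)^2/\mathsf q(v)$. For $v=(l_0+\eps,-l_1,\dots,-l_{N-1})$ we have $l\cdot v=\mathsf q(l)+\eps l_0\le\mathsf q(v)$. Letting $\eps\downarrow0$ gives $\tau\le\mathsf q(l)$. Since $\Re(\Box P/P)=\mathsf q(l)-\tau$, the claim follows.

\emph{Step 2. If $P\in\mathcal P$, then $P_t:=e^{t\Box}P\in\mathcal P$ for all $t\ge0$.}

If a polynomial $P$ of degree at most $n$ has no zero within distance $\delta$ of $\zeta$, then factorisation on lines and Cauchy's estimates give
\begin{equation}\tag{A.1}\label{eq:der}
|\partial^\alpha P(\zeta)|\le C_n\delta^{-|\alpha|}|P(\zeta)|.
\end{equation}
So there is a least $a\in[0,\infty)$ such that $P_1$ has no zeros in $\Tcal+ae$ for any $P\in\mathcal P$. By dilation, $P_t$ has none in $\Tcal+a\sqrt t\,e$. Suppose that $a>0$. By translation invariance and compactness there is $P\in\mathcal P$ with $P_1(ae)=0$. Applying \eqref{eq:der} to a derivative of top order shows that $\kappa:=\inf_y|P(ae+iy)|$ is positive.

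Fix $t'<1$ and $\eps>0$. Let $(t_k,y_k)$ be a minimising sequence for $e^{\eps t}|P_t(ae+iy)|$ on $[0,t']\times\R^N$, with $t_k\to t_0$. By \eqref{eq:der} for $P_{t_k}$, the polynomials $P(\cdot+iy_k)$ have bounded coefficients. They share their top-degree part, so a subsequence converges to some $\tilde P\in\mathcal P$. The function $e^{\eps t}|\tilde P_t(ae+iy)|$ is positive and attains its minimum over $[0,t']\times\R^N$ at $(t_0,0)$. If $t_0>0$, then $\Re(\Box\tilde P_{t_0}/\tilde P_{t_0})(ae)\le-\eps$. This contradicts Step 1 applied to $\tilde P_{t_0}(\cdot+a\sqrt{t_0}\,e)$. Hence $t_0=0$, and the infimum is at least $\kappa$. Letting $t'\uparrow1$ contradicts $P_1(ae)=0$. So $a=0$.

\emph{Step 3. Conclusion.}

As in \cite{LS}, we generate the interaction by differential operators. We have
\[
F(z):=\int e^{z\cdot S}\,dS=\prod_{k\ge1}\big(1+z\cdot z/\lambda_k^2\big),
\]
where the $\lambda_k$ are the positive zeros of the Bessel function of order $N/2-1$. No factor vanishes on $\Tcal$. Indeed, if $v\in V$ and $\mathsf q(v+iy)$ is real, then $y$ is $\mathsf q$-orthogonal to $v$, so $\mathsf q(v+iy)=\mathsf q(v)-\mathsf q(y)>0$.

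Since $\frac12\|S_x+S_y\|_2^2=1+S_x\cdot S_y$, the integral in the proposition is a positive multiple of
\[
\prod_{\{x,y\}}\exp\Big(\frac\beta2(\nabla_{z_x}+\nabla_{z_y})^2\Big)\prod_xF(z_x).
\]
Each of these operators preserves polynomials without zeros in $\Tcal^{\T}$. To see this at a given point $(z_x)$, apply Step 2 to $w\mapsto P(\dots,z_x+w-\delta e,z_y+w-\delta e,\dots)$ with $\delta>0$ small, and evaluate at $w=\delta e$.

Now approximate $F$ by its partial products, which are bounded by $e^{\|z\|_2}$. The operators are Gaussian averages over real translations of $z$, so the resulting polynomials converge locally uniformly. Their limit is positive at real fields. By Hurwitz's theorem it has no zeros in $\Tcal^{\T}$.\qed

\begin{thebibliography}{99}\small
\bibitem{BEST} T. van Aardenne-Ehrenfest and N. G. de Bruijn, Circuits and trees in oriented linear graphs, \emph{Simon Stevin} 28 (1951).
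\bibitem{BO} T. Ba{\l}aban and M. O'Carroll, Low temperature properties for correlation functions in classical $N$-vector spin models, \emph{Comm. Math. Phys.} 199 (1999).
\bibitem{BU} C. Benassi and D. Ueltschi, Loop correlations in random wire models, \emph{Comm. Math. Phys.} 374 (2020).
\bibitem{BT} I. Benjamini and V. Tassion, Homogenization via sprinkling, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53 (2017).
\bibitem{CKS} E. Carlen, S. Kusuoka and D. Stroock, Upper bounds for symmetric Markov transition functions, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23 (1987).
\bibitem{DLM} M. Derezi\'nski, F. Liang and M. Mahoney, Exact expressions for double descent and implicit regularization via surrogate random design, \emph{NeurIPS} (2020).
\bibitem{DP} J.-D. Deuschel and A. Pisztora, Surface order large deviations for high-density percolation, \emph{Probab. Theory Related Fields} 104 (1996).
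\bibitem{Du} F. Dunlop, Analyticity of the pressure for Heisenberg and plane rotator models, \emph{Comm. Math. Phys.} 69 (1979).
\bibitem{FBJ} M. E. Fisher, M. N. Barber and D. Jasnow, Helicity modulus, superfluidity, and scaling in isotropic systems, \emph{Phys. Rev. A} 8 (1973).
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity I, \emph{Comm. Math. Phys.} 62 (1978).
\bibitem{FR1} J. Fr\"ohlich and P.-F. Rodriguez, Some applications of the Lee--Yang theorem, \emph{J. Math. Phys.} 53 (2012).
\bibitem{FR2} J. Fr\"ohlich and P.-F. Rodriguez, On cluster properties of classical ferromagnets in an external magnetic field, \emph{J. Stat. Phys.} 166 (2017).
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976).
\bibitem{GOR} M. Gell-Mann, R. J. Oakes and B. Renner, Behavior of current divergences under $SU_3\times SU_3$, \emph{Phys. Rev.} 175 (1968).
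\bibitem{GJ} J. Glimm and A. Jaffe, \emph{Quantum Physics: A Functional Integral Point of View}, 2nd ed., Springer (1987).
\bibitem{HL} P. Hasenfratz and H. Leutwyler, Goldstone boson related finite size effects in field theory and critical phenomena with $O(N)$ symmetry, \emph{Nuclear Phys. B} 343 (1990).
\bibitem{KKT} D. Karger, P. Klein and R. Tarjan, A randomized linear-time algorithm to find minimum spanning trees, \emph{J. ACM} 42 (1995).
\bibitem{Ko} Y. Kozitsky, The Lee--Yang property of isotropic vector ferromagnets and lattice fields, arXiv:2603.18675.
\bibitem{LT} B. Lees and L. Taggi, Exponential decay of transverse correlations for $O(N)$ spin systems and related models, arXiv:2006.06654.
\bibitem{LS} E. H. Lieb and A. D. Sokal, A general Lee--Yang theorem for one-component and multicomponent ferromagnets, \emph{Comm. Math. Phys.} 80 (1981).
\bibitem{MS} O. McBryan and T. Spencer, On the decay of correlations in $SO(n)$-symmetric ferromagnets, \emph{Comm. Math. Phys.} 53 (1977).
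\bibitem{OAI} OpenAI, Spontaneous magnetization in the quantum Heisenberg ferromagnet, preprint, github.com/openai/math (2026).
\bibitem{Os} H. Osada, Diffusion processes with generators of generalized divergence form, \emph{J. Math. Kyoto Univ.} 27 (1987).
\bibitem{PL} O. Penrose and J. L. Lebowitz, On the exponential decay of correlation functions, \emph{Comm. Math. Phys.} 39 (1974).
\bibitem{Ra} B. R\'ath, A short proof of the phase transition for the vacant set of random interlacements, \emph{Electron. Commun. Probab.} 20 (2015).
\bibitem{Ti} \'A. Tim\'ar, Boundary-connectivity via graph theory, \emph{Proc. Amer. Math. Soc.} 141 (2013).
\end{thebibliography}

\end{document}
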